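# The Lorentzian Lichnerowicz conjecture for real-analytic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the conformal group of a closed real-analytic Lorentzian manifold of dimension at least 3 preserves a metric in the conformal class, unless the manifold is conformally flat.

## 1. Introduction

A group of conformal transformations is *essential* if it preserves no metric in the conformal class. By the theorem of Ferrand and Obata, the round sphere is the only closed Riemannian manifold with essential conformal group. D'Ambra and Gromov [DG] asked whether, in other signatures, essentiality forces conformal flatness. Frances [Fr1] gave counterexamples in every signature $(p,q)$ with $p,q\ge2$. The remaining case is the *Lorentzian Lichnerowicz conjecture*: a closed Lorentzian manifold of dimension $n\ge3$ with essential conformal group is conformally flat.

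The best previous results are the following.

* Frances and Melnick [FM2] proved it for analytic 3-manifolds when the identity component of the group is essential.
* Melnick and Pecastaing [MP] proved it for analytic manifolds with finite fundamental group.
* Dumitrescu, Frances, Melnick, Pecastaing and Zeghib [DFMPZ] proved a local version. On a closed analytic Lorentzian manifold that is not conformally flat, each conformal vector field is inessential near each point.
* Pecastaing [P1] proved it for essential actions of noncompact simple groups, and obtained partial results for solvable groups [P2].
* For transitive actions in any signature, Belraouti, Deffaf, Raffed and Zeghib [BDRZ] treated groups whose noncompact semisimple part is the Möbius group, and [BDZ] treated semisimple groups. Mehidi [Meh] proved the conjecture for compact quotients of conformally homogeneous Lorentzian spaces; see also [LMZ].

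We prove the analytic case with no assumption on the dimension, the topology or the group. The group may be discrete.

**Theorem.** *Let $M$ be a closed connected manifold of dimension $n\ge3$ with a real-analytic Lorentzian conformal structure. If $M$ is not conformally flat, then $G=\operatorname{Conf}(M)$ preserves a smooth metric in the conformal class.*

Locally homogeneous conformal structures are analytic. The theorem therefore also settles the locally homogeneous case, including the incomplete structures left open in [Meh]. We do not treat general $C^\infty$ metrics.

**Outline.** If $G$ is noncompact, the curvature and all its derivatives are aligned with a null direction at each point (§3). If there are several such directions, local boost symmetries produce an invariant metric (§5). Otherwise there is an invariant analytic lightlike foliation. Curvature then gives an invariant metric, except along leaves on which it is polynomial (§4). A maximum principle shows that such leaves have no contracting holonomy (§6). Foliation theory finishes the proof (§§7–8).

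We use Zeghib's idea of approximate stability [Z] and Frances's holonomy sequences [Fr2]. We also use the principle that recurrence produces isotropy ([Gr], [FM2]), and the degenerate Kundt metrics of relativity [CHPP].

## 2. Conventions

Assume that $M$ is not conformally flat. A compact group is inessential, so assume that $G$ is noncompact.

A *density* is a section of $\mathcal D=|\Lambda^nT^*M|^{1/n}$. Positive densities correspond to metrics in the conformal class. By taking geometric means, we may replace $G$ by a subgroup of finite index, and $M$ by a finite cover to which $G$ lifts. So we assume that $G$ preserves a time orientation.

A *partial scale* is a continuous $G$-invariant density $\rho\ge0$ that is smooth where it is positive.

**Lemma 2.1.** *If at each point some partial scale is positive, the Theorem holds.*

*Proof.* Choose finitely many partial scales $\rho_i$ without common zero. Let $\chi$ be smooth and unbounded, zero on $[0,1]$, with $\chi'>0$ on $(1,\infty)$. The equation $\sum\chi(\rho_i/\rho)=1$ defines a smooth positive invariant density $\rho$. ∎

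Let $\mathbb T=\mathbb R^{2,n}$ and $\mathfrak g=\mathfrak{so}(2,n)=\Lambda^2\mathbb T$. Let $P\subset O(2,n)$ be the stabilizer of a null ray $\mathbb R_+X$. The conformal structure defines a principal $P$-bundle $\hat M\to M$ with normal Cartan connection $\omega$ [CS]. A point of $\hat M$, or *frame*, is a conformal basis of some $T_xM$ together with the value at $x$ of a Weyl connection. A frame identifies the fibre of the tractor bundle $\hat M\times_P\mathbb T$ with $\mathbb T$, and $T_xM$ with $X^\perp/X$.

For $Y\in\mathfrak g$ put $\tilde Y=\omega^{-1}(Y)$, and let $\exp(\hat x,Y)$ be its time-one flow. The curvature $\kappa:\hat M\to\Lambda^2\mathfrak g^*\otimes\mathfrak g$ vanishes on $\mathfrak p$, and its components are the Weyl and Cotton tensors. Define
$$J^0=\kappa,\qquad J^{p+1}(Y,\dots)=\tilde YJ^p .$$
These *jets* are $G$-invariant, $P$-equivariant maps into tensor representations of $O(2,n)$. By analyticity, they do not all vanish at any frame.

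We use three known facts.

* **(F1)** $G$ acts properly on $\hat M$.
* **(F2)** Local conformal vector fields extend to the universal cover $\tilde M$, where they form a finite-dimensional Lie algebra $\mathfrak k$. Those vanishing at $x$ correspond under $\omega$ to the elements of $\mathfrak p$ that annihilate all $J^p(\hat x)$ ([A], [Gr], [Mel]).
* **(F3)** On an analytic Lorentzian manifold that is not conformally flat, a conformal field is linearizable at each of its zeros [FM1]. In particular, a nonzero field cannot vanish on a hypersurface.

We use elementary subanalytic geometry freely [BM]. *Generic* means outside a nowhere dense subanalytic set. The solution space of a linear system with analytic coefficients depends meromorphically on the parameters. A meromorphic family of subspaces extends analytically along any analytic arc not contained in its polar set. We pass to subsequences without comment.

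## 3. Admissible lines

Let $\ell\subset\mathbb T$ be a null line, and let $\ell'$ be a null line not orthogonal to it. The *boost* $\ell\wedge\ell'$, suitably normalized, acts by $1$ on $\ell$, by $-1$ on $\ell'$, and by $0$ on their orthogonal complement. Its eigenvalues in a representation are called *weights*. The subspace of weight $\ge w$ depends only on $\ell$.

**Definition.** A null line $\ell\subset X^\perp$, $\ell\neq\mathbb RX$, in the tractor fibre at $x$ is *admissible* if all jets at $x$ have weight $\ge0$ with respect to $\ell$. Its *direction* is its image in $T_xM$. The same definition applies to complex lines.

**Lemma 3.1.**

1. *If $\Pi\ni X$ is a real isotropic plane, then $\Pi_{\mathbb C}$ contains at most one admissible line.*
2. *The real admissible lines over $M$ form a compact analytic set.*
3. *If there are several real admissible lines at $x$, they are the null lines of a Lorentzian subspace $E_x\subset X^\perp$, and $\Lambda^2E_x$ annihilates the jets.*

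*Proof.* Choose an isotropic plane dual to $\Pi$. This embeds $\mathfrak{sl}(\Pi)$ in $\mathfrak g$. Since $\mathfrak{sl}(\Pi)\cap\mathfrak p$ has codimension one, $\kappa$ vanishes on pairs of elements of $\mathfrak{sl}(\Pi)$. So the corresponding fields $\tilde Y$ define a local action of $SL(\Pi)$ on $\hat M$. The formula
$$\Psi_p(h[X])=h\cdot J^p(\hat xh)$$
defines analytic functions on an interval around $[X]$ in $\mathbb P(\Pi)$. The size of this interval is uniform for bounded frames $\hat x$.

Let $\ell\subset\Pi_{\mathbb C}$ be admissible. A nilpotent $N\in\mathfrak{sl}(\Pi)_{\mathbb C}$ with image $\ell$ has weight $1$. Thus $\tilde N^qJ^p(\hat x)$ has weight $\ge q$, and vanishes for large $q$. Hence each $\Psi_p$ is rational, with no pole other than $\ell$. Statements 1 and 2 follow once we show that some $\Psi_p$ is nonconstant.

Suppose all are constant. Then
$$\mathfrak l=\{Y\in\mathfrak g:\ \tilde YJ^p=-Y\cdot J^p\text{ at }\hat x\text{ for all }p\}$$
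strictly contains $\mathfrak p$. For $Y,Y'\in\mathfrak l$, the condition on $J^{p+1}$ gives, at $\hat x$,
$$\tilde Y\tilde Y'J^p=Y\cdot Y'\cdot J^p+\widetilde{[Y,Y']}J^p .$$
If $Y'\in\mathfrak p$, then $[\tilde Y,\tilde Y']=\widetilde{[Y,Y']}$, and antisymmetrizing gives $[Y,Y']\in\mathfrak l$. Since $\mathfrak g/\mathfrak p$ is irreducible, $\mathfrak l=\mathfrak g$. Taylor's formula now gives $\kappa(\exp(\hat x,Y))=e^{-Y}\kappa(\hat x)$. So $\kappa(\hat x)$ vanishes on all nearby conjugates of $\mathfrak p$. Hence $\kappa\equiv0$, a contradiction.

For 3, distinct real admissible lines are not orthogonal, by 1. The jets therefore have weight exactly $0$ for their boost. So $\Lambda^2E_x$ annihilates the jets, where $E_x$ is the span of the admissible lines. It follows that all null lines of $E_x$ other than $\mathbb RX$ are admissible. By 1, $X\notin E_x$, so $E_x$ is Lorentzian. ∎

A *leaf* is a lightlike hypersurface carrying an admissible line that is parallel along it and whose direction is its null direction. An *admissible foliation* is an analytic foliation by leaves, together with its analytic line bundle $\ell$.

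**Lemma 3.2.** *Each admissible line lies on a unique germ of leaf, which depends continuously on it. An analytic family of admissible lines along a timelike arc extends locally to an admissible foliation.*

*Proof.* Fix a null line $\ell_0\subset X^\perp$, $\ell_0\neq\mathbb RX$, with stabilizer $\mathfrak q\subset\mathfrak g$. The elements of $\mathfrak q$ have weight $\ge0$. By Taylor's formula, the set of frames at which $\ell_0$ is admissible is invariant under the flows of $\tilde Y$, $Y\in\mathfrak q$. On this set $\kappa(\mathfrak q,\mathfrak q)\subset\mathfrak q$.

Vary the curve $\exp(\hat x,tY)$ by moving $Y$ in a direction $Y'\in\mathfrak q$. The $\omega$-value $\zeta$ of the variation satisfies $\dot\zeta=Y'-[Y,\zeta]+\kappa(Y,\zeta)$, so it stays in $\mathfrak q$. Thus $\exp(\hat x,\mathfrak q)$ is locally the integral manifold of $\omega^{-1}(\mathfrak q)$ through $\hat x$. Its projection is the leaf. Timelike arcs are transverse to leaves, which gives the last statement. ∎

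**Lemma 3.3.** *Let $A_k\in CO(1,n-1)\subset P$ act on a null basis $(\eta,e_1,\dots,e_{n-2},\xi)$ by $\operatorname{diag}(a_k,c_k,\dots,c_k,b_k)$, with $a_kb_k=c_k^2$ and $0<b_k\le a_k$. Suppose that $A_k\to\infty$ in $P$, that $c_k$ is bounded above, that $\hat x_k\to\hat x$, and that each sequence $A_kJ^p(\hat x_k)$ is bounded. Then $\xi$ is the direction of an admissible line at $\hat x$.*

*Proof.* $A_k$ multiplies a component of weight $w$ and homogeneity $e$ by $c_k^{-e}(a_k/c_k)^{-w}$. All components of $\kappa$ have $e\ge1$. By induction and $P$-equivariance, so do those of $J^p$. If $a_k/c_k$ were bounded, then $c_k\to0$ and all jets would vanish at $\hat x$. So $a_k/c_k\to\infty$, and the components with $w<0$ vanish at $\hat x$. ∎

**Proposition 3.4.** *There is an admissible line at every point.*

*Proof.* By Lemma 3.1(2), it suffices to find one arbitrarily near a given ball. Let $f_k\to\infty$ in $G$. Since $M$ has finite volume, there are points $x_k$ in the ball at which the conformal factors of $f_k$ are bounded above. Write $f_k\hat x_k=\hat y_kF_k$ with convergent frames $\hat x_k,\hat y_k$. Then $F_k\to\infty$ in $P$, the vectors $F_kJ^p(\hat x_k)$ are bounded, and $|F_kX|\ge\varepsilon>0$.

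Use the Cartan decomposition of $O(2,n)$ to split $\mathbb T=R_k^+\oplus R_k^0\oplus R_k^-$. On these summands the singular values of $F_k$ tend to $\infty$, to positive limits, and to $0$ respectively. Put $R^-=\lim R_k^-$.

*We may assume $X\notin R^-$.* Otherwise write $X=X_k^++X_k^0+X_k^-$, with $X^+_k,X^0_k\to0$. Then $F_kX_k^0$ and $F_kX_k^-$ tend to $0$, so $|F_kX_k^+|\ge\varepsilon/2$. Consider the path of null rays
$$z_k(t)=[t^2X_k^++tX_k^0+X_k^-],\qquad t\ge1,$$
stopped when $|t^2X_k^+|+|tX_k^0|$ reaches a small $\delta$. Its length is $O(\delta)$, and the length of $F_kz_k$ tends to $0$.

Lift these two paths to short paths $h_k(t),h_k'(t)$ in $O(2,n)$ starting at $1$. Take the paths in $\hat M$ from $\hat x_k$ and $\hat y_k$ with these developments. Since $f_k$ preserves $\omega$, at their endpoints $F_k$ is replaced by $h_k'^{-1}F_kh_k$. This moves the base point by $O(\delta)$ and achieves $X\notin R^-$.

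Now replace the compact factors in the Cartan decomposition by their limits. We obtain $A_k\to\infty$ in a closed Weyl chamber of a split torus, such that $A_kJ^p(\hat x)$ is bounded and $A_kX\not\to0$. Here $\hat x=\lim\hat x_k$. Let $U$ be a maximal unipotent subgroup normalized by the torus, on which conjugation by $A_k$ is bounded. By the Bruhat decomposition, some $u\in U$ conjugates the torus into $P$. Since $uA_ku^{-1}A_k^{-1}$ is bounded, $uA_ku^{-1}$ has the same two properties as $A_k$. After a conjugation in $P$, Lemma 3.3 applies. ∎

**Proposition 3.5.** *Either generic points have several admissible lines, or generic points have exactly one. In the second case these lines extend to an admissible foliation of $M$, preserved by all local conformal maps.*

*Proof.* Call a point *single* if it has only one admissible line $\ell$. A point with an admissible line $\ell$ fails to be single exactly when

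$(*)$ some $\ell\wedge w$, with $w\in X^\perp$ and $\langle\ell,w\rangle\ne0$, annihilates the jets.

Let $y(t)$ be a timelike analytic arc whose points are single for small $t>0$. Curve selection gives an analytic family $\ell(z)$ of admissible lines at $y(z^q)$, for some $q\geq1$. If $\zeta^q=1$, then $\ell(\zeta z)$ is a complex admissible line at the same point.

Let $z>0$. If $\ell(\zeta z)$ were not orthogonal to $\ell(z)$, the real or imaginary part of $\ell(z)\wedge\ell(\zeta z)$ would satisfy $(*)$. So these lines are orthogonal, identically in $z$. Replacing $z$ by $\zeta'z$, all the lines $\ell(\zeta z)$ are mutually orthogonal. In particular $\ell(\zeta z)$ is orthogonal to its complex conjugate and to $\Pi=\mathbb RX+\ell(z)$. As $\Pi^\perp/\Pi$ is Euclidean, $\ell(\zeta z)\subset\Pi_{\mathbb C}$. Lemma 3.1(1) gives $\ell(\zeta z)=\ell(z)$.

Thus $\ell$ is analytic in $t$, and Lemma 3.2 gives an admissible foliation near $y(0)$. There $(*)$ is a rank condition on an analytic linear system, so it holds generically or fails generically. Hence no hypersurface separates an open set of single points from an open set of non-single points. This proves the dichotomy. If generic points are single, every point is $y(0)$ for such an arc, and the local foliations agree. ∎

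## 4. Admissible foliations

Let $\mathcal F$ be an admissible foliation with null direction $\mathcal N$. Put $\mathcal S=T\mathcal F/\mathcal N$ and $\nu=TM/T\mathcal F$. The conformal structure gives $\mathcal N\otimes\nu\cong\mathcal D^{-2}$.

**Lemma 4.1.** *Locally there are analytic coordinates $(u,x,v)$, with $x\in\mathbb R^{n-2}$, and a metric in the class of the form*
$$g=2\,du\,(dv+H\,du+W)+h,\tag{4.1}$$
*where $h=h_{ij}(u,x)dx^idx^j$, the form $W=W_i\,dx^i$ is affine in $v$, and $H$ is quadratic in $v$. The leaves are the levels of $u$.*

*Proof.* In the tractor splitting of a metric [BEG], $\ell$ is spanned by some $(0,\xi,\varrho)$. Rescale the metric so that $\varrho=0$; this is an ODE along $\mathcal N$. That $\ell$ is parallel along leaves now means that $\nabla_V\xi\in\mathcal N$ and $\mathsf P(V,\xi)=0$ for $V\in T\mathcal F$, where $\mathsf P$ is the Schouten tensor.

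Take $\xi=\nabla u=\partial_v$. This gives (4.1) with $\partial_vh=0$. For such a metric $\operatorname{Ric}_{vi}=\frac12\partial_v^2W_i$, so $W$ is affine in $v$. Modulo terms independent of $v$, one then has $\operatorname{Ric}_{uv}=H_{vv}$ and $\operatorname{Scal}=2H_{vv}$, so $\mathsf P_{uv}=H_{vv}/(n-1)$. Admissibility says that the tractor curvature on $(\partial_v,\partial_u)$ preserves $\ell$. This forces the Cotton component $\partial_v\mathsf P_{uv}$ to vanish. ∎

Two metrics (4.1) in the class differ by a factor independent of $v$. Changes of chart, and conformal maps preserving $\mathcal F$, are therefore triangular in $(u,x,v)$ and affine in $v$.

**Adapted connections.** For a 1-form $\Upsilon$, write $\nabla+\Upsilon$ for the Weyl connection
$$\nabla_VY+\Upsilon(V)Y+\Upsilon(Y)V-g(V,Y)\Upsilon^\sharp .$$
Call a Weyl connection *adapted* if $\mathcal N$ is parallel. From $\nabla du=\frac12\partial_vg$, the adapted connections are $D=\nabla+(\frac12W_v+s\,du)$, with $s$ an arbitrary function. They satisfy
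$$D\partial_v=(W_v+H_v\,du)\otimes\partial_v .$$
So $\mathcal N$ has a canonical connection, with curvature $\Omega=d(W_v+H_v\,du)$.

The connections induced *along the leaves* on $\mathcal S$, $\nu$ and $\mathcal D$ are also independent of $s$. On $\nu$ we get the Bott connection. On $\mathcal S$ we get the pullback of the Weyl connection $\bar D=\nabla^h+\frac12W_v$ on the $x$-space.

**Conformal fields.** A field $K$ with $L_Kg=2\lambda_Kg$ that preserves $\mathcal F$ has the form
$$K=K^u(u)\partial_u+\bar K(u,x)+\big(K^1(u,x)v+q(u,x)\big)\partial_v,\qquad K^1+(K^u)'=2\lambda_K,$$
where $\bar K$ is tangent to the $x$-space. Suppose that $K^u$, $(K^u)'$ and $\bar K$ vanish on a leaf $L$. The conformal Killing equation then gives, on $L$,
$$K=q\,\partial_v,\qquad \partial_u\bar K=-(d_xq+qW_v)^\sharp.\tag{4.2}$$
By (F3), $q\not\equiv0$ on $L$ if $K\ne0$.

**Basic tensors.** Let $i,j\ge0$ with $i+j>0$. A *basic tensor of type $(i,j)$* is an analytic section $T$ of some bundle $(\nu^*)^{i}\otimes(\mathcal S^*)^{\otimes e}\otimes\mathcal D^{j-e}$ with two properties:

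* it is independent of $v$ in the charts (4.1);
* it is invariant under all local conformal maps that preserve $\mathcal F$.

Its norm $|T|$ is a section of $|\nu^*|^i\otimes\mathcal D^j$. Its leafwise derivative $DT$ is basic of type $(i,j+1)$. The curvature $\bar R$ of $\bar D$, and $H_{vv}=\Omega(\partial_v,\partial_u)$, are basic of type $(0,2)$.

*A nonzero basic tensor exists, and it can be taken with $j>0$ if $\Omega\not\equiv0$.* Indeed, if $\Omega\not\equiv0$, take $H_{vv}$ or $d_xW_v$. If both vanish, take $\Omega$ itself, which then has type $(1,1)$. If $\Omega\equiv0$, we can choose charts in which $\partial_v$ is parallel, hence Killing. Take the leading nonzero component of the Weyl tensor (the Cotton tensor if $n=3$) for the filtration $\mathcal N\subset T\mathcal F\subset TM$. It has $i\ge0$ by admissibility.

Now suppose that $\mathcal F$ is defined on $M$ and is $G$-invariant. Let $T\not\equiv0$ be basic of type $(i,j)$. Near a point of a leaf $L=\{u=0\}$, write $T=u^lT'$ with $T'|_L\not\equiv0$. We call $T'du^l|_L$ the *leading term* of $T$; it has type $(i+l,j)$. By compactness there is a least integer $p_T$ such that, at every point of $M$, one of $T',DT',\dots,D^{p_T}T'$ is nonzero.

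**Definition.** The leaf $L$ is *$T$-polynomial* if $i+l>0$ and $D^{p_T+1}T'=0$ on $L$.

In that case some $D^pT$ has a nonzero *parallel* leading term on $L$, of type $(i+l,j+p)$.

**Lemma 4.2.** *If the leaf through $y$ is not $T$-polynomial, some partial scale is positive at $y$.*

*Proof.* If $i+l=0$, use $|D^pT|^{1/(j+p)}$ for a suitable $p$. Otherwise, by analyticity, $D^eT'(y)\ne0$ for some $e>p_T$. Define $\rho\ge0$ on $M$ by
$$\sum_{p\le p_T}|D^pT'|^2\rho^{2(e-p)}=|D^eT'|^2 .$$
The equation is homogeneous in $T'$, so $\rho$ is well defined and invariant. The left side is a nonzero polynomial in $\rho$ with nonnegative coefficients and no constant term. So $\rho$ is continuous, and analytic where positive. ∎

## 5. Several admissible lines

**Proposition 5.1.** *The Theorem holds if generic points have several admissible lines.*

*Proof.* Let $d\ge2$ be the largest value taken by $\dim E_x$ on an open set. Choose a ball $O$ on which $E$ is analytic of rank $d$. We also write $E$ for its image in $TM$. By (F2), $\mathfrak{so}(E_x)$ is realized by an algebra $\mathfrak b_x$ of conformal fields vanishing at $x$. Let $\mathfrak k_0\subset\mathfrak k$ be generated by the $\mathfrak b_x$, $x\in O$. We have $d<n$, since otherwise the curvature would vanish.

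*Step 1: local structure.* Let $\nabla^E$ be the unique Weyl connection for which $E$ and $E^\perp$ have zero mean curvature. By $\mathfrak{so}(E)$-invariance, the second fundamental form of $E^\perp$ vanishes. That of $E$ is skew, and it vanishes if $d\ge3$. So $E^\perp$ is tangent to the fibres of a conformal submersion $\pi:O\to\Sigma$. The algebra $\mathfrak b_x$ preserves $\nabla^E$. It therefore fixes the fibre through $x$ pointwise and depends only on $\pi(x)$.

At $\pi(x)$ there is a unique $\mathfrak b_x$-invariant value of a Weyl connection. This gives a $\mathfrak k_0$-invariant Weyl connection on $\Sigma$, on which $\mathfrak k_0$ is transitive. Either this connection is flat, or its curvature defines an invariant metric. In both cases $\mathfrak k_0$ maps onto the isometry algebra of a metric of constant curvature on $\Sigma$. If $d\ge3$, then $O$ is conformal to a product of $\Sigma$ with a Riemannian manifold, and $\mathfrak k_0$ consists of the conformal fields tangent to $E$.

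*Step 2: continuation.* Realize the model of $\Sigma$ in $\mathbb W=\mathbb R^{d+1}$, as an affine hyperplane (the *flat type*) or as a quadric (the *curved type*). Then $\pi(x)$ spans the line annihilated by the isotropy of $x$ in $\mathfrak k_0$. So $\pi$ continues to a meromorphic equivariant map $[\pi]:\tilde M\dashrightarrow\mathbb P(\mathbb W)$.

On $O$, the tractor subbundle $E$ equals $\{(0,V,g(V,\mathsf H)):V\perp\ker d\pi\}$, where $\mathsf H$ is the mean curvature of the fibres. So it too has a meromorphic continuation $\mathcal E$. Generically $\mathcal E$ is nondegenerate, and $\Lambda^2\mathcal E$ lies in the isotropy of $\mathfrak k_0$. Where $\mathcal E$ is Lorentzian it generically equals $E$, by maximality of $d$.

We claim that $\mathcal E$ is generically Lorentzian. In the flat type this holds because $d\pi|_{\mathcal E}$ is conformal up to sign. In the curved type, suppose that a hypersurface $S$ separates a region $O_+$, where $\mathcal E=E$, from a region $O_-$, where $\mathcal E$ is spacelike. Work near a generic point $y\in S$.

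No leaf meets both regions, since the condition $\ell\subset\mathcal E$ propagates analytically along a leaf. Taking limits, we get leaves $L_\pm\subset\overline{O_\pm}$ through $y$. Both are tangent to $S$ at $y$. By Lemma 3.1(1) they coincide, so they equal $S$.

A leaf through a point of $O_+$ is invariant under a boost at that point, so $[\pi]$ maps it into a projective hyperplane. The same then holds for $S=L_+$. But $S$ is $\mathfrak k_0$-invariant and $\mathbb W$ is irreducible. This contradiction proves the claim.

*Step 3: curved type with $d\ge3$.* For a suitable multiple $\Phi$ of $\pi$, we have on $O$
$$g(K,V)=\pm\langle K\Phi,d\Phi(V)\rangle,\qquad d\Phi(K)=K\Phi+\lambda_K\Phi\qquad(K\in\mathfrak k_0\cong\mathfrak{so}(\mathbb W)).\tag{5.1}$$
The form $g(K,K')=\pm\langle K\Phi,K'\Phi\rangle$ determines $\pm\Phi\otimes\Phi$ linearly. So this tensor extends analytically to $\tilde M$, and (5.1) persists wherever it is nonzero. The function $\sigma=\pm\langle\Phi,\Phi\rangle$ is a constant multiple of the trace of $g|_{\mathfrak k_0}$ with respect to the Killing form. Hence $g/|\sigma|$ is invariant under all conformal maps of $\tilde M$. It suffices to show that $\sigma$ has no zero $y$.

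Suppose $\Phi(y)=0$. The orbit of $y$ is then isotropic, so it has dimension at most $1$. Hence a noncompact simple ideal of $\mathfrak k_0$ fixes $y$. It acts linearly in exponential coordinates, so its orbits near a timelike ray from $y$ are spacelike. But its generic orbits are tangent to all of $E$, a contradiction.

Suppose $\Phi(y)$ is nonzero and null. Since $E$ is generically Lorentzian, $\sigma$ does not change sign near $y$. So $d\sigma(y)=0$. By (5.1), every $K$ preserving the line of $\Phi(y)$ vanishes at $y$. Take $K=\Phi(y)\wedge e$ and $K'=\Phi'\wedge e$, where $\Phi'$ is null and dual to $\Phi(y)$, and $e$ is a unit vector orthogonal to both. Then $K$ and $[K,K']$ vanish at $y$, and $\lambda_{[K,K']}(y)\ne0$. Thus $K'(y)\in\ker dK_y$ and $d\lambda_K(K'(y))\ne0$. For a linearizable field, the divergence is constant on the zero set, whose tangent space is $\ker dK_y$. This contradicts (F3).

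*Step 4: a foliation in the remaining cases.* Let $d=2$. Along a generic timelike arc through any given point, $E$ extends analytically and its discriminant does not change sign. So its two null lines are analytic. By Lemma 3.2, there are exactly two germs of admissible foliation at each point. On a double cover we get a $G$-invariant admissible foliation $\mathcal F$. Let $T=\bar R$ if $\bar R\not\equiv0$; otherwise let $T$ be any nonzero basic tensor.

In the flat type with $d\ge3$, a parallel null line on $\Sigma$ gives a meromorphic admissible line. By Lemma 3.2 it extends to an admissible foliation $\mathcal F$ of $\tilde M$. Let $T=\bar R$, which is the curvature of the Riemannian factor and is nonzero. Generically, $|D^pT|^2$ is the squared norm of the $p$-th derivative of the curvature of $\nabla^E$. So these densities descend to $M$ and are $G$-invariant. This is all that the proof of Lemma 4.2 requires.

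In both cases boost invariance forces $T$ to have type $(0,j)$. Moreover, $\mathfrak k_0$ contains fields $B$ and $K_\pm\ne0$ that preserve $\mathcal F$ and satisfy $[B,K_\pm]=\pm K_\pm$.

*Step 5: no leaf is $T$-polynomial.* Suppose that $L=\{u=0\}$ is. Then $T$ vanishes on $L$. So $\bar R|_L=0$, and $B,K_\pm$ are tangent to $L$. Choose the chart so that $h=dx^2$ and $W_v=0$ on $L$.

Each of these fields $K$ acts on the $x$-space of $L$ by a similarity, with constant factor $\lambda_K$. It preserves a parallel leading term of some type $(l,j')$ with $l>0$. So $l(K^u)'(0)+j'\lambda_K=0$, and $K^1=e\lambda_K$ on $L$, where $e=2+j'/l\ge2$.

Replacing $B$ by $-B$ if necessary, assume $\lambda_B\ge0$, and let $K\ne0$ satisfy $[B,K]=K$. The eigenvalues of $\operatorname{ad}\bar B$ on similarities have real part $0$ or $-\lambda_B$. So $\bar K=0$ on $L$. Then $(K^u)'(0)=0$, and (4.2) applies.

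The field $K$ preserves the family of connections $\bar D$. Differentiating this fact in $u$ shows that $\partial_u\bar K=-\nabla q$ is affine on $L$. So $q$ is a nonzero polynomial of degree at most $2$. The relation $[B,K]=K$ reads $\bar Bq=(e\lambda_B+1)q$. But the eigenvalues of $\bar B$ on such polynomials have real part at most $2\lambda_B$, a contradiction.

Lemmas 4.2 and 2.1 finish the proof. ∎

## 6. Polynomial leaves do not contract

From now on generic points have one admissible line, and $\mathcal F$ is the foliation of Proposition 3.5.

Call a leaf *polynomial* if it is $T$-polynomial for every nonzero basic tensor $T$. Let $\mathcal B$ be the union of the polynomial leaves. If some leaf is not $T$-polynomial, then $T$ or $D^{p_T+1}T$ is a nonzero basic tensor with $j>0$ that vanishes on $\mathcal B$. Hence **either $\mathcal B=M$, or $\mathcal B$ is a finite union of compact leaves.**

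Fix a smooth metric $g$ in the class and a smooth adapted connection $D$. Fix null fields $\xi,\eta$, with $\xi$ spanning $\mathcal N$ and $g(\xi,\eta)=1$. Put $\alpha=g(\xi,\cdot)$, and identify $\mathcal S$ with $\{\xi,\eta\}^\perp$. Lengths refer to an auxiliary Riemannian metric. Write
$$Dg=-2\theta\otimes g,\qquad D\xi=\beta\otimes\xi,\qquad D\eta=(2\theta-\beta)\otimes\eta+\Gamma,$$
where $\Gamma$ takes values in $\mathcal S$.

The linear holonomy of a leafwise loop is $\exp\int(\beta-2\theta)$. If a leaf carries a nonzero parallel leading term of type $(i',j)$, then
$$i'(2\theta-\beta)+j\theta\ \text{ is exact on that leaf.}\tag{6.1}$$

For a local conformal map $f$ preserving time orientation, define positive functions $a,b,c$, a function $s$ and a section $r$ of $\mathcal S$ by
$$f^*g=c^2g,\quad df(\xi)=b\,\xi,\quad df(\eta_r)=a\,\eta,\quad f^*D=D+s\alpha,$$
where $\eta_r=\eta+r-\frac12|r|^2\xi$. Then $ab=c^2$. By (F1), a sequence in $G$ is bounded if $a^{\pm1},c^{\pm1},r,s$ are bounded along some sequence of points.

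The components of $df(V)$ along $\eta,\mathcal S,\xi$ have sizes
$$a|\alpha(V)|,\qquad c|V_{\mathcal S}-\alpha(V)r|,\qquad b|g(V,\eta_r)|.\tag{6.2}$$
Pull back the formulas for $Dg$, $D\xi$ and $D\eta$, and read the last one modulo $\xi$ and $\eta_r$. This gives
$$d\log c=\theta-f^*\theta+s\alpha,\qquad d\log b=\beta-f^*\beta,\tag{6.3}$$
$$\nabla^{\mathcal S}_Vr=(\theta-\beta)(V)\,r-\Gamma(V)-s\,(V_{\mathcal S}-\alpha(V)r)+O\big(\tfrac ac|df(V)|\big).\tag{6.4}$$
Here $\nabla^{\mathcal S}$ is a metric connection, and the implied constant does not depend on $f$.

**Lemma 6.1.** *Given $\varepsilon,c_0>0$, there are a constant $C$ and a neighbourhood of $\mathcal B$ on which every local conformal map satisfies*
$$|s|\le C(1+a)+\varepsilon|r|,\qquad\text{and}\qquad a+|s|\le C+\varepsilon|r|\ \text{ wherever }c\ge c_0.$$

*Proof.* Consider maps $f_k$ at points $y_k\to y\in\mathcal B$ such that $R=1+a+|r|+|s|\to\infty$. It suffices to prove two statements:

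(i) if $c\ge c_0$, then $a=o(R)$;

(ii) if $a=o(R)$, then $s=o(R)$.

Basic tensors of type $(0,2)$ vanish on the leaf $L=\{u=0\}$ through $y$. So we can choose (4.1) with $h=dx^2$, $W_v=0$ and $H_{vv}=0$ on $L$. Introduce rescaled coordinates by
$$(u,x,v)=y_k+(u_*/R,\ x_*,\ Rv_*).$$
In these coordinates the infinite jet of (4.1) at the origin converges to that of the Minkowski metric. The Christoffel symbols of $D$ at the origin tend to $0$. Consider the frame formed by $f_k^*D$, the null vectors $\eta_r/R$ and $R\xi$, and an orthonormal basis of their orthogonal complement. It is bounded in the rescaled coordinates, so all jets $J^p$ tend to $0$ at this frame.

(i) The map $f_k$ sends this frame to a bounded frame of $M$ multiplied by $\operatorname{diag}(a/R,c,\dots,c,Rb)$. Consider the components of the derivatives of $\kappa$ in the translation directions of $\mathfrak g$. At the bounded frame they equal those at the source, multiplied by factors $(R/a)^ic^{-j}$. Here $j\ge0$, because Weyl and Cotton tensors have weights between $-2$ and $2$. If $c\ge c_0$ and $a/R\not\to0$, all these derivatives vanish at a limit frame. Then $M$ is conformally flat, a contradiction.

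(ii) Choose a basic tensor $T=u^lT'$ of type $(i,j)$ with parallel leading term on $L$. Let $\gamma(\tau)$ be a projectively parametrized null geodesic transverse to $\mathcal F$. Choose a parallel section $z$ of $\mathcal N$ along it with $g(z,\dot\gamma)>0$. Let $\vartheta(\tau)$ be $|T|^2$, measured with the metric $g/g(z,\dot\gamma)$ and the generator $\dot\gamma$ of $\nu$. Then $\vartheta\,d\tau^{2i+j}$ is conformally invariant and independent of the parameter, up to a constant factor.

Apply this at $y_k$ with initial velocity $\eta_r/R$, and at $f_k(y_k)$ with initial velocity $\eta$. In both cases take $D_{\dot\gamma}\dot\gamma=0$ initially. We get functions $\vartheta_k$ and $\vartheta_k^*$. Since $f_k$ preserves projective parameters,
$$\vartheta_k(\tau)=\text{const}\cdot\vartheta_k^*\Big(\frac{(a/R)\,\tau}{1-(s/R)\tau}\Big)\,\big(1-(s/R)\tau\big)^{-2(2i+j)}.\tag{6.5}$$

In the rescaled coordinates, the jet of the source geodesic converges to that of an affinely parametrized line, and $T'$ converges to a constant. After normalization, the Taylor series of $\vartheta_k$ therefore converges to a nonzero polynomial $Q_1$, coming from the factor $u^{2l}$.

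The Taylor coefficients $t_p$ of $\vartheta_k^*$ are analytic functions of convergent initial data. The ring of analytic germs is Noetherian. So there is $p_0$ such that, for each $p$, we have $|t_p|\le C_p\max_{q\le p_0}|t_q|$ for large $k$. Since $a/R\to0$, the normalized Taylor series of $\vartheta_k^*((a/R)\,\cdot)$ converges to a nonzero polynomial $Q_2$.

If $s/R\to\sigma\ne0$, then (6.5) gives
$$Q_1(\tau)=\text{const}\cdot Q_2\big(\tau/(1-\sigma\tau)\big)\,(1-\sigma\tau)^{-2(2i+j)}.$$
The right side has a pole at $1/\sigma$, a contradiction. ∎

Put $\mu=(c^2+b)^{1/2}$. The next lemma follows a leafwise path by a slightly tilted path whose image is under control.

**Lemma 6.2.** *Given $\varepsilon,\Lambda,\mu_0>0$, there is a neighbourhood $U$ of $\mathcal B$ with the following property. Let $\gamma:[0,1]\to U$ be a leafwise path of length at most $\Lambda$. Let $f_k\in G$ and $y_k\to\gamma(0)$.*

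1. *Suppose $\mu_k(y_k)\to0$. Then there are $y_k'\to\gamma(1)$ such that the increments of $\log c_k$ and $\log b_k$ from $y_k$ to $y_k'$ are eventually within $\varepsilon$ of $\int_\gamma\theta$ and $\int_\gamma\beta$.*
2. *Suppose $\mu_k\ge\mu_0$ on a fixed neighbourhood of $\gamma$, and $|r_k(y_k)|\to\infty$. Then there are $y_k'\to\gamma(1)$ such that the increment of $\log|r_k|$ is eventually within $\varepsilon$ of $\int_\gamma(\theta-\beta)$.*

*Proof.* Extend $\dot\gamma$ to a time-dependent field $V_0$ tangent to $\mathcal F$. Starting at $y_k$, follow the field
$$V=V_0+\chi\,\frac{2g(V_0,\eta_r)}{|r|^2}\,\eta ,$$
where $0\le\chi\le1$ is chosen below. Then $g(V,\eta_r)=(1-\chi)g(V_0,\eta_r)$. Where $|r|\ge1$ we have $|V-V_0|=O(1/|r|)$. We use Lemma 6.1 with a small $\varepsilon'$.

For 1, let $\chi$ be a smooth function of $b|r|/\mu$, equal to $0$ below $1$ and to $1$ above $2$. Where $\chi\ne0$, both $1/|r|$ and $a/|r|$ are at most $\mu$. Where $\chi\ne1$, we have $b|r|\le2\mu$. So while $\mu$ is small, (6.2) and Lemma 6.1 give
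$$|V-V_0|+|df_k(V)|=O(\mu),\qquad s\alpha(V)=O(C\mu+\varepsilon').$$
By (6.3), $\log\mu$ has bounded derivative along the path. So $\mu$ tends to $0$ uniformly on it, the paths converge to $\gamma$, and (6.3) gives the increments.

For 2, take $\chi=1$. Then $|df_k(V)|=O(c+a/|r|)$, and (6.4) gives
$$V\log|r|=(\theta-\beta)(V)+O\Big(\frac{1+a+|s|}{|r|}+\frac{a^2}{c|r|^2}\Big).$$
If $c^2\ge\mu_0^2/2$, use the second estimate of Lemma 6.1. Otherwise $b\ge\mu_0^2/2$, so $a$ and $a^2/c$ are bounded, and we use the first estimate. In both cases the error is as small as we wish while $|r|$ is large. We conclude as before. ∎

Call a leafwise path *contracting* if $\int\theta\le-1$ and $\int(\theta-\beta)\ge1$. Such a path has $\int\beta\le-2$.

**Proposition 6.3.**

1. *Polynomial leaves have trivial linear holonomy.*
2. *If $\mathcal B=M$, there is a point at which no contracting path starts.*

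*Proof.* If either statement fails, there is a compact set $Q$ such that from each point of $Q$ a contracting path leads into the interior of $Q$. For 2, take $Q=M$.

For 1, take a loop with linear holonomy less than $1$. By (6.1) with $i'>0$, it has $\int\theta<0$ and $\int(\theta-\beta)>0$. Let $Q$ be a flow box $\{|u|\le\delta\}$ around its base point. From a point of $Q$, go to the centre of its plaque, and then follow the lift of a fixed high power of the loop. These paths have bounded length, and they approach $\mathcal B$ as $\delta\to0$. So Lemma 6.2 applies to them with small $\varepsilon$.

First, $\mu$ is bounded below on $Q$, uniformly over $G$. Otherwise choose $f_k$ with $\min_Q\mu_k\to0$, attained at $y_k$. Lemma 6.2(1) gives points of $Q$ where $\mu_k$ is smaller still. The same lemma then gives a bound $\mu\ge\mu_0$ on a neighbourhood of our paths, since its points can be joined along leaves to the interior of $Q$.

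In case 1, decrease $\delta$ to suit this $\mu_0$. Then $|r|$ is bounded on $Q$, uniformly over $G$. Otherwise Lemma 6.2(2), applied at the maxima of $|r_k|$ on $Q$, gives larger values.

Now let $f_k\to\infty$. Choose a closed ball in $Q$ all of whose points have a single admissible line. By volume, it contains points $y_k$ at which $c_k$ is bounded above. At these points $a_k$ and $s_k$ are bounded, by Lemma 6.1 and the bound $\mu\ge\mu_0$. Since $\mu^2=b(1+a)$, the $b_k$ are bounded below. As $f_k\to\infty$, we must have $a_k\to0$.

Apply Lemma 3.3 with the two null directions exchanged. It gives an admissible line in the direction $\lim\eta_{r_k}$, which differs from $\mathcal N$. This contradicts the choice of the ball. ∎

**Corollary 6.4.** *Let $L$ be a compact polynomial leaf. Suppose there is a nonzero basic tensor with $j>0$. Then $\nu$, $\mathcal N$ and $\mathcal D$ have nonzero parallel sections over $L$, and the stabilizer $G_L$ of $L$ preserves them.*

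*Proof.* On $L$ there is a parallel leading term of type $(i',j')$ with $i',j'>0$. By Proposition 6.3 and (6.1), both $\theta$ and $\beta$ are exact on $L$. Measured with parallel sections, an element of $G_L$ has constant factors $a,b,c$ on $L$. They satisfy $ab=c^2$ and $a^{i'}c^{j'}=1$. The volume of $L$ gives $bc^{n-2}=1$. Hence $a=b=c=1$. ∎

## 7. Unipotent isotropy

Consider the following property.

**(U)** At every point, some nonzero local conformal field vanishes and acts trivially on the fibres of $\mathcal N$, $\mathcal S$ and $\nu$.

This is a rank condition on $\mathfrak k$. So it holds everywhere once it holds on a set of positive measure.

**Lemma 7.1.** *Suppose that a nonempty $G$-invariant open set carries a continuous positive invariant density of finite volume. Then (U) holds.*

*Proof.* Choose $p$ so that, generically, the annihilator of $J=(J^0,\dots,J^p)$ in $\mathfrak p$ is the isotropy algebra and has minimal dimension. In the given open set, choose a compact set of generic points with more than two thirds of the volume. Let $f_k\to\infty$. A positive measure set of points $x$ in this compact set returns to it along a subsequence.

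For such $x$ we get $F_k\to\infty$ in $P$, with $F_kJ(\hat x)\to J(\hat y)$ and $|F_kX|^{\pm1}$ bounded. The $P$-orbits of $J(\hat x)$ and $J(\hat y)$ have equal dimension. Algebraic orbits are locally closed, with boundary of smaller dimension. So these two orbits coincide, and $F_k$ is the product of a bounded sequence with a sequence in the stabilizer of $J(\hat x)$.

The algebraic group fixing both $J(\hat x)$ and $X$ is therefore noncompact. Its Lie algebra contains a nonzero element that is nilpotent or $\mathbb R$-diagonalizable. An element of the second kind is a multiple of a boost, and gives two admissible lines at $x$. So the element is nilpotent. It preserves $\mathcal F$, so it acts trivially on $\mathcal N$, $\mathcal S$ and $\nu$. ∎

Let $\mathfrak k_1\subset\mathfrak k$ be the ideal of fields tangent to $\mathcal F$. In a chart, let $\mathfrak a_t\subset\mathfrak k_1$ consist of the fields with $\bar K=0$ on $L_t=\{u=t\}$. For generic $t$ these subspaces form an analytic curve in a Grassmannian of $\mathfrak k$. We extend this curve analytically to all $t$.

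**Lemma 7.2.** *Suppose that (U) holds and $\mathcal B\ne\emptyset$. Then $\Omega\equiv0$, and the curve $t\mapsto\mathfrak a_t$ is nonconstant in every chart.*

*Proof.* Let $K$ be as in (U), at a generic point $y\in L_t$. Then $K^u(t)=(K^u)'(t)=0$. We claim that $K^u\equiv0$.

By Lie's classification, the algebra $\mathfrak k/\mathfrak k_1$ of analytic fields in $u$ has dimension at most $2$ or is $\mathfrak{sl}_2$. In the first case no nonzero element has a double zero at a generic point, and the claim holds. In the second case, the orders of vanishing at every point are $0,1,2$. Then no leaf is $\mathfrak k$-invariant, so $\mathcal B=M$. At $y$, the time-$\tau$ flow of $K$ has $a=c=1$ and $r=O(\tau)$. By (6.3), its $s$ is a fixed nonzero multiple of $\tau(K^u)''(t)$. Lemma 6.1 gives $(K^u)''(t)=0$, and the claim follows.

On $L_t$, the field $\bar K$ preserves $\bar D$ and has zero 1-jet at $y$. So $K\in\mathfrak a_t$. By (4.2) and (F3), $\mathfrak a_t$ is an abelian ideal of $\mathfrak k_1$, identified with a space of functions $q(x)$. Every generic point is a zero of a nonzero such function, so $\dim\mathfrak a_t\ge2$.

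Let $\mathfrak h$ be the sum of the $\mathfrak a_t$ over an interval of generic $t$. It is a sum of abelian ideals, hence nilpotent. So $\mathfrak a_t$ meets the centre of $\mathfrak h$ in a nonzero subspace $\mathfrak z_t$. For an analytic family $K_t\in\mathfrak a_t$, the derivative $\dot K_t$ lies in $\mathfrak h$. By (4.2), its $x$-component on $L_t$ is
$$V_q=(d_xq+qW_v)^\sharp .$$

Fix a generic $t$ and a nonzero $q_0\in\mathfrak z_t$. Change the chart, on a smaller open set, so that $q_0=1$. The elements of $\mathfrak h$ then have $K^1=0$ on $L_t$, so they act on its $x$-space by Killing fields of $h$. The field $V_{q_0}=W_v^\sharp$ comes from a central element, so it annihilates every $q\in\mathfrak a_t$.

By Engel's theorem there is a nonconstant $q_1\in\mathfrak a_t$ that $\mathfrak h$ maps to constants. So $V_{q_1}q_1=|dq_1|^2$ is a nonzero constant. The Killing equation for $V_{q_1}$ is
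$$2\operatorname{Hess}q_1+dq_1\otimes W_v+W_v\otimes dq_1=0 .$$
Contracting with $\nabla q_1$ gives $W_v=0$ on $L_t$.

Thus $V_{q_0}=0$, which says that $q_0\partial_v$ is parallel along $L_t$. Hence $\dim\mathfrak z_t=1$, and the derivative of a family in $\mathfrak z_t$ stays in $\mathfrak z_t$. So $\mathfrak z_t$ is spanned by a fixed conformal field, which is everywhere tangent to $\mathcal N$. In a chart where this field is $\partial_v$, we have $W_v=H_v=0$. So $\Omega\equiv0$. Finally, $V_{q_1}\ne0$ shows that $\mathfrak a_t$ is nonconstant. ∎

## 8. End of the proof

We use three classical theorems on a transversely oriented analytic foliation of codimension one of a closed connected manifold.

* Either it has finitely many compact leaves, each with nontrivial holonomy, or it is a fibration over the circle (Reeb, Haefliger [H]).
* If it has no compact leaf and no linear holonomy, then every leaf is dense (Sacksteder [S]).
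* If it has no holonomy, then its lift to the universal cover is a product $\tilde L\times\mathbb R$ (Novikov [No]).

We also use the following observation.

**Collar principle.** Let $\psi\ge0$ be continuous on a closed collar of a compact leaf $L$, zero exactly on $L$, and analytic elsewhere. Suppose that each $f\in G_L$ preserves the germ of $\psi$ along $L$. For small $\varepsilon$, let $U_\varepsilon$ be the component of $\{\psi<\varepsilon\}$ containing $L$. Then $G_L$ preserves $U_\varepsilon$ and $\psi|_{U_\varepsilon}$. It also preserves every analytic density on $U_\varepsilon\setminus L$ whose germ it preserves.

Indeed, the identity $\psi\circ f=\psi$ continues analytically as long as the image stays in the collar. The identity itself keeps the image away from the outer boundary.

### 8.1. The case $\mathcal B\neq M$

By Lemmas 4.2 and 2.1, it suffices to find a partial scale that is positive along a given leaf $L\subset\mathcal B$. We may assume $G=G_L$. A nonzero partial scale exists, so (U) holds by Lemma 7.1, and Lemma 7.2 applies.

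Since $\Omega\equiv0$, Corollary 6.4 gives a nonzero parallel section $Z$ of $\mathcal N$ near $L$, with $G$-invariant germ.

Consider the lifts of elements of $G$ that preserve a given lift of $L$. They act on a transversal by germs tangent to the identity, and these germs include the holonomy of $L$. The curve $\mathfrak a_u$ is equivariant under them. Its Plücker coordinates span a space of germs of dimension at least $2$. Let $\varphi_1,\varphi_2$ be elements with the highest and second highest orders of vanishing at $u=0$.

The function $w=\varphi_2/\varphi_1$ has a pole at $0$, and the lifts act on it by affine maps. These are translations, because the germs are tangent to the identity. So $dw$ is a well-defined meromorphic 1-form near $L$, with $G$-invariant germ.

Use $Z$ to identify $|\nu^*|$ with $\mathcal D^2$. Choose a basic tensor $T$ of type $(i,j)$ with parallel leading term on $L$. We obtain two densities with invariant germs:
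$$\rho_1=|dw|^{1/2},\qquad\rho_2=|T|^{1/(2i+j)}.$$
Up to positive analytic factors they equal $|u|^{-e_1}$ and $|u|^{e_2}$, with $e_1>0$ and $e_2\ge0$.

The collar principle applies to $\psi=\rho_2/\rho_1$. The density $(\rho_1^{e_2}\rho_2^{e_1})^{1/(e_1+e_2)}$ is analytic and positive across $L$. Multiplying it by a cutoff function of $\psi$ gives the required partial scale.

### 8.2. The case $\mathcal B=M$

Take the last nonzero leafwise derivative of a nonzero basic tensor. This is a leafwise parallel basic tensor $T$, of type $(i,j)$ with $i>0$. We choose it with $j>0$ if $\Omega\not\equiv0$. Its zero set is a finite union of compact leaves. By Proposition 6.3, no leaf has linear holonomy.

**Step 1: fibrations.** Suppose that $\mathcal F$ is a fibration over $S^1$. Then $\theta$ is exact on each leaf. For $j>0$ this is Corollary 6.4. For $j=0$, the form $\beta$ is closed, and $2\theta-\beta$ is exact on leaves. If $\beta$ were not exact on the fibres, a contracting loop would start at every point, contrary to Proposition 6.3(2).

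So there are smooth positive leafwise parallel densities $\rho$. Pushing forward $\rho^n$ is a $G$-equivariant bijection from these onto the smooth positive measures $m_\rho$ on $S^1$. It suffices to find an invariant such measure.

Write $|T|=\varsigma\rho^j$, with $\varsigma$ a section of $|T^*S^1|^i$. The finite measure $(\varsigma\,m_\rho^{j/n})^{1/(i+j/n)}$ does not depend on $\rho$, so it is invariant. If $T$ has no zero, this measure is smooth and positive. Otherwise $G$ preserves both this measure and a nonempty finite subset of $S^1$. It then acts on $S^1$ through a finite group, and we average.

Assume from now on that $\mathcal F$ is not a fibration.

**Step 2: $\Omega\equiv0$.** Suppose not, so that $j>0$. We prove (U), which contradicts Lemma 7.2.

*(a) There is a compact leaf $L$.* We may assume $G=G_L$. By Corollary 6.4, $G$ and the holonomy group $\mathcal H\ne1$ act transversally by germs tangent to the identity. Choose $\phi\in\mathcal H$ of the form $\phi(u)=u-\lambda u^{l+1}+\cdots$, with $\lambda>0$ and $l$ minimal. On the side $u>0$ it has an analytic Fatou coordinate $t\sim Cu^{-l}$, in which $\phi(t)=t+1$. This asymptotic formula can be differentiated.

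No nontrivial $\phi_1\in\mathcal H$ is tangent to the identity to higher order; the argument is due to Nakai [Na]. Such an element would satisfy
$$\phi_1(t)-t\sim C_1t^{-\delta},\qquad \phi_1'(t)-1\sim-\delta C_1t^{-\delta-1},$$
with $\delta>0$ and $C_1\ne0$. For integers $m_k\sim\tau k^\delta/C_1$, the maps $\phi^{-k}\phi_1^{m_k}\phi^k$ converge locally in $C^1$ to $t\mapsto t+\tau$. Take $\tau=t_0-\phi_1(t_0)$ with $t_0$ large, and compose with $\phi_1$. For large $k$ the result has a hyperbolic fixed point. This gives a leaf with linear holonomy, which is excluded.

A conjugate of $\phi$ by a germ tangent to the identity agrees with $\phi$ to order $l+1$. It follows that the germs coming from $\mathcal H$ and $G$ all commute with $\phi$. They are therefore translations in $t$. So $dt$ defines a closed 1-form on a one-sided collar of $L$, with $G$-invariant germ.

On this collar define a density $\rho$, a section $Z$ of $\mathcal N$ and a function $\psi$ by
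$$|T|=\rho^j|dt|^i,\qquad \rho^2g(Z,\cdot)=dt,\qquad DZ=\psi\,dt\otimes Z .$$
Here $\rho^2g$ is the metric determined by $\rho$. The last equation makes sense because $Z$ is leafwise parallel.

The density $\rho$ is asymptotic to a positive power of $u$, and $Z$ to a negative power, up to nonvanishing factors. So $|\psi|$ is comparable to $u^{-1}|du/dt|$, that is, to $u^l$. The collar principle, applied to $|\psi|$, gives an invariant open set on which $\rho$ is invariant and bounded. Lemma 7.1 gives (U).

*(b) There is no compact leaf.* Then all leaves are dense and $T$ has no zero. So $a^ic^j$ is bounded above and below, uniformly over $G$ and $M$. Suppose that (U) fails.

The changes of frame with parameters $(r,s)$ form a unipotent group. Over some open set, it acts with trivial stabilizer on a finite jet $J(\hat x)$. Unipotent orbits are closed, so there is an inequality
$$|r|+|s|\le N\big(1+|J(\hat x\cdot(r,s))|\big)^N .$$
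By Baire's theorem, $N$ can be chosen uniformly on some ball $O$. Thus at points of $O$, a bound on $|\log c|$ bounds $a^{\pm1}$, $r$ and $s$.

Let $f_k\to\infty$. Then $|\log c_k|\to\infty$ uniformly on $O$. By connectedness and volume, $\varepsilon_k=\sup_Oc_k\to0$. Since $\max_Mc_k\ge1$, there are points $y_k\to y$ with $c_k(y_k)=\sqrt{\varepsilon_k}$. At these points $\mu_k\to0$. Join $y$ to $O$ by a leafwise path. Lemma 6.2(1) gives points of $O$ at which $c_k$ is comparable to $\sqrt{\varepsilon_k}$. This contradicts the definition of $\varepsilon_k$.

**Step 3: there is no compact leaf.** Suppose that $L$ is one. If $j=0$, then $|T|^{1/i}$ is a holonomy-invariant transverse measure. If $j>0$, Corollary 6.4 and Step 2 give a parallel section of $\mathcal N$ near $L$. This turns $|T|^{2/(2i+j)}$ into such a measure. In both cases the measure is locally finite and has full support near $L$. So $L$ has trivial holonomy and $\mathcal F$ is a fibration, a contradiction.

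In particular, $T$ has no zero.

**Step 4: conclusion when $j>0$.** On $\tilde M$, a parallel section of $\mathcal N$ turns $|T|^{2/(2i+j)}$ into a nonvanishing closed 1-form $du$ defining the foliation. All lifts of elements of $G$ act affinely on $u$. As there is no linear holonomy, there is no holonomy.

So $u$ identifies the leaf space of $\tilde M$ with an open interval. The image of $\pi_1M$ acts on it freely and cocompactly by affine maps. Either the interval is $\mathbb R$ and $\pi_1M$ acts by translations, or it is a half-line, say $u>0$, and $\pi_1M$ acts by homotheties.

Accordingly $du$ or $du/u$ descends to a 1-form $\alpha_0$ on $M$, which $G$ preserves up to constant factors. Then $G$ preserves the smooth positive density $(|T|/|\alpha_0|^i)^{1/j}$ up to constant factors. These factors equal $1$, because the total volume is finite.

**Step 5: conclusion when $j=0$.** Now $|T|^{1/i}$ gives a $G$-invariant nonvanishing closed 1-form. Choose $\xi$ so that this form is $\alpha$. Then $a=1$ for all $f\in G$, and $\beta=2\theta$ along leaves. The form $\beta$ is closed by Step 2.

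Suppose that $[\alpha]$ and $[\beta]$ are linearly independent in $H^1(M,\mathbb R)$. At every point there are then loops with $\int\alpha$ bounded and $\int\beta\to-\infty$. The flow of $\eta$ trivializes the foliation of $\tilde M$. So each such loop is homotopic to a leafwise path followed by a transverse segment of bounded length. Thus a contracting path starts at every point, contrary to Proposition 6.3(2).

Since $[\alpha]\neq0$, we get $\beta=\lambda\alpha+d\varphi$ for a constant $\lambda$ and a function $\varphi$. Replace $\xi$ by $e^{-\varphi}\xi$ and $g$ by $e^{\varphi}g$. This leaves $\alpha$ unchanged and gives $\beta=\lambda\alpha$. By (6.3), $c^2=b$ is constant for every $f\in G$. The total volume gives $c=1$. So $G$ preserves $g$, and the Theorem is proved. ∎
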